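\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\eps}{\epsilon}
\newcommand{\ex}{\mathbf{E}}
\newcommand{\pr}{\mathbf{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\gh}{\mathfrak{g}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\tunif}{t_{\mathrm{unif}}}
\newcommand{\defn}{\smallskip\noindent\textbf{Definition.}\ }

\title{The mixing time of the giant component\\ of a percolated transitive graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

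\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a vertex-transitive graph on $n$ vertices, of any degree, whose isoperimetric dimension exceeds an absolute constant. Consider supercritical bond percolation on $G$ with bounded mean degree. We show that the relaxation time of the giant component has the order of the relaxation time of $G$ plus a term of size about $\log^2 n$, and that its mixing time has at most the order of the uniform mixing time of $G$ plus the same term. In particular the mixing time is $\Theta(\log^2 n)$ on every transitive expander, throughout the supercritical phase. The known results for $\mathcal G(n,p)$ and for the hypercube are special cases. The proof shows that the giant component is a ``decorated copy'' of $G$: once pieces of roughly logarithmic size are discounted, its Dirichlet form dominates that of $G$ up to a constant factor.
\end{abstract}

\section{Introduction}

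Random walk on a finite connected graph $H$ has two basic time scales. The mixing time $\tmix(H)$ is the time needed to approach equilibrium from the worst starting vertex, and the relaxation time $\trel(H)$ is the inverse of the spectral gap (Section~\ref{s:mixing} has the definitions). This paper asks what happens to them when a graph is replaced by the giant component of a random subgraph.

The answer has been found for one host graph at a time. For the complete graph, Benjamini, Kozma and Wormald~\cite{BKW} and Fountoulakis and Reed~\cite{FR} showed that the giant component mixes in time $\Theta(\log^2n)$. For boxes in a fixed Euclidean lattice, percolation does not change the order of the mixing time~\cite{BM,MR,Pete}. Diskin and Krivelevich~\cite{DK} obtained $O(\log^2n)$ for pseudorandom graphs with a small spectral ratio. The hypercube, which Benjamini and Mossel asked about in 2003, was settled in 2025 by Anastos, Diskin, Lichev and Zhukovskii~\cite{ADLZ}. See~\cite{DEKK,DKKM} for expansion of the giant component in other hosts of growing degree. In all these cases the answer is the time scale of the host plus the time needed to leave a path of length $\log n$. We prove that this is a general law.

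We consider a sequence of connected simple vertex-transitive graphs $G=(V,E)$ with $n\to\infty$ vertices and degree $d$, which may depend on $n$. Each edge is open with probability $p$, and $\Cl_o$ is the open cluster of a vertex $o$. Put $\eta=10^{-4}$ and fix $0<a<1$. We assume that edge boundaries in $G$ satisfy
\begin{equation}\label{iso}
|\partial U|\ge a\,d\,|U|^{1-\eta}\qquad\text{whenever }|U|\le n/2,
\end{equation}
and that $p$ is supercritical, with bounded mean degree:
\begin{equation}\label{super}
p\le 1-a,\qquad pd\le 1/a,\qquad \liminf_{n\to\infty}\pr_{(1-a)p}(|\Cl_o|\ge k)\ge a\quad\text{for every }k.
\end{equation}
The last condition holds, for some $a$, if $p$ is supercritical in the sense of Easo and Hutchcroft~\cite{EH}, which means that a linear-sized cluster has probability bounded below even after $p$ is lowered by a constant factor. By comparison with a branching process it also holds if $d\to\infty$ and $pd$ is a constant larger than $1$. Define
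\[
\Phi(k)=\min\Big\{\frac{|\partial U|}{2d}:k\le|U|\le \frac n2\Big\},\qquad M=\min\{k\in\mathbb N:\Phi(k)\ge C_0\log n\},
\]
where $C_0$ is a large constant depending on $a$. Always $\log n\le M=O((\log n)^{1/(1-\eta)})$. If sets of at most $\log^2n$ vertices satisfy $|\partial U|\ge ad|U|$, then $M=\Theta(\log n)$.

Throughout, $c$ and $C$ are positive constants depending only on $a$, the number $n$ is large, and a.a.s.\ means with probability tending to $1$. We write $\tunif(G)$ for the uniform ($L^\infty$) mixing time of $G$.

\begin{thm}\label{main}
Assume \eqref{iso} and \eqref{super}. Then a.a.s.\ there is a cluster $K$ with at least $cn$ vertices, all other clusters have fewer than $M$ vertices, and
\begin{gather}
c\big(\trel(G)+\log^2n\big)\le\trel(K)\le C\big(\trel(G)+M^2\big),\label{mainrel}\\
\tmix(K)\le C\big(\tunif(G)+M^2\big).\label{mainmix}
\end{gather}
\end{thm}

\begin{cor}\label{examples}
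Assume \eqref{super}. The following hold a.a.s.
\begin{enumerate}
\item[(a)] If $G$ is a transitive expander of any degree, that is, $|\partial U|\ge ad|U|$ for $|U|\le n/2$, then $\tmix(K)=\Theta(\log^2n)$. The same is true for the hypercube.
\item[(b)] If $G$ has bounded degree and diameter $n^{o(1)}$, then \eqref{mainrel} and \eqref{mainmix} hold with $M=(\log n)^{1+o(1)}$, for some constants $c$ and $C$.
\item[(c)] If $G$ is the permutahedron, the Cayley graph of $S_m$ generated by adjacent transpositions, then $\trel(K)=\Theta(m^3)$ and $\tmix(K)=O(m^3\log m)$.
\end{enumerate}
\end{cor}

\begin{proof}
We may decrease $a$ as needed. Expanders have $\tunif=O(\log n)$, and the hypercube has $\tunif=O(d\log d)$. The permutahedron has $\trel=\Theta(m^3)$ and $\tunif=O(m^3\log m)$~\cite{DSC}. The last two graphs are subgraphs of hypercubes, so $|\partial U|\ge|U|(d-\log_2|U|)$ by Harper's inequality (see~\cite{CDE}). For $|U|\ge2^{d/2}$ use instead $|\partial U|\ge d|U|/\trel(G)$. This gives \eqref{iso} and $M=\Theta(\log n)$ in (a) and (c). For (b), Tessera and Tointon~\cite{TT} proved that a transitive graph of diameter at most $n^{1/q}$ has $|\partial U|\ge c(q)|U|^{1-1/q}$ for $|U|\le n/2$.
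\end{proof}

The lower bound in \eqref{mainrel} is the easy part. It comes from a pendant path and from an eigenfunction of $G$. For the upper bounds, Section~\ref{s:mixing} defines a \emph{decorated copy} of $G$ and bounds eigenvalues and exit times in such a graph (Theorem~\ref{mixthm}). Sections~\ref{s:explore} and~\ref{s:compare} show that the giant component is one (Theorem~\ref{structure}), and Section~\ref{s:final} completes the proof. The notion is modelled on the decorated expanders of~\cite{BKW}. As in~\cite{FR}, it matters that only connected sets have to be controlled.

The earlier upper bounds all pass through isoperimetry of the giant component. For a general host this cannot give \eqref{mainrel}, because Cheeger's inequality may lose a square. The permutahedron, for example, has a cut of conductance $O(m^{-2})$, so Cheeger's inequality gives at best $m^4$ even before percolation. We compare Dirichlet forms directly. A flow in $G$ is sent along sprinkled paths, and the resulting error, which has mean zero, is carried away by the clusters that were present before sprinkling. This gives a comparison in expectation. After a little smoothing by the random walk of $G$, matrix concentration makes it hold for all functions at once. Resistances and matrix concentration were combined in the sparsifiers of Spielman and Srivastava~\cite{SS}, but those need logarithmic mean degree.

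Our percolation input builds on the proof of supercritical sharpness for infinite transitive graphs by Diskin, Easo, Radhakrishnan, Sudakov and Tassion~\cite{DERST}. Lemma~\ref{touches} is their exploration argument, reworked so that its constants do not depend on the degree. For infinite graphs, their estimate has recently led to sharp anchored isoperimetric inequalities~\cite{DLRSV}. A cruder inequality is enough here.

We end the introduction with three remarks.

1. The upper bound holds for the whole spectrum. Theorem~\ref{mixthm} gives $1/\lambda_i(K)\le C(1/\lambda_i(G)+M^2)$ for all $2\le i\le|K|$, where $\lambda_i$ is the $i$th smallest eigenvalue of the normalised Laplacian.

2. Some homogeneity is needed. In regular expanders that are not transitive, even of large girth, the second largest supercritical cluster can have polynomial size~\cite{KLS}.

3. Two cases remain open. When $M\gg\log n$ and $\trel(G)\ll M^2$, the two sides of \eqref{mainrel} do not match; we expect the correct additive term to be $M\log n$. Also, our concentration argument needs high dimension, so low-dimensional tori and their relatives are not covered. We have not tried to optimise $\eta$.

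\section{Mixing times}\label{s:mixing}

\subsection{Definitions}

Let $H$ be a finite graph, with combinatorial Laplacian $\Delta_H$. Inner products and the norm $\|f\|$ refer to counting measure. Put
\[
\En_H(f)=\langle f,\Delta_Hf\rangle=\sum_{xy\in E(H)}(f(x)-f(y))^2,\qquad \|f\|_H^2=\sum_x\deg_H(x)f(x)^2 .
\]
For a vertex set $A$, let $\vol(A)$ be the sum of its degrees and $\partial_HA$ its edge boundary. If $H$ has no isolated vertices, let $\mu_1(U)\le\mu_2(U)\le\cdots$ be the min-max values of $\En_H(f)/\|f\|_H^2$ over functions supported in $U$. For connected $H$, the relaxation time of the lazy simple random walk is $\trel(H)=2/\mu_2(V(H))$. The mixing time $\tmix(H)$ is the first time at which this walk is within total variation distance $1/4$ of its stationary distribution $\pi$, from every starting vertex. It satisfies $\tmix\ge(\trel-1)\log2$.

Let $\tau_Z$ be the time at which simple random walk hits a set $Z$. We use the standard bound $\ex_\pi\tau_Z\le\trel(H)/\pi(Z)$ (see~\cite[Chapter 3]{AF}) and the following result.

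\begin{thm}[Oliveira~\cite{O}, Peres and Sousi~\cite{PS}]\label{hitting}
There is an absolute constant $C$ such that every finite connected graph satisfies $\tmix(H)\le C\max\{\ex_x\tau_Z:x\in V(H),\ \pi(Z)\ge1/4\}$.
\end{thm}

On the host graph, $P$ is the lazy transition matrix. We write $P_e=1/(2d)$ for $e\in E$, and $P(A,B)=\sum_{x\in A,y\in B}P(x,y)$, with the same convention for other matrices. Let $L=I-P$, with eigenvalues $0=\lambda_1<\lambda_2\le\dots\le\lambda_n\le1$. By transitivity, $\max_{x,y}|ne^{-tL}(x,y)-1|=\sum_{i\ge2}e^{-t\lambda_i}$, and $\tunif(G)$ is the time at which this equals $1/2$. Thus $\trel(G)\log2\le\tunif(G)\le\trel(G)\log(2n)$. Under \eqref{iso}, Cheeger's inequality and the heat kernel bound of Morris and Peres~\cite[Theorem 1]{MP} give
\begin{equation}\label{heat}
\trel(G)\le Cn^{2\eta},\qquad \max_{x,y}P^t(x,y)\le C\big(t^{-5000}+1/n\big)\quad(t\ge1),
\end{equation}
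where $5000=1/(2\eta)$.

\defn A \textbf{scale} is a power of two $T$ with $\log n\le T\le n^{1/50}$. Given a scale, we always write $s=\lceil T^{1/100}\rceil$ and $Q=P^s$.

\subsection{Decorated copies}

Let $H$ be a subgraph of $G$. Functions on $H$ are extended by zero to $V$, and $f_\pm$ are the positive and negative parts of $f$.

\defn A function $f$ on $H$ is \textbf{stripped} if, for each $t\ge0$, all components in $H$ of $\{f_+>t\}$ and of $\{f_->t\}$ have at least $M$ vertices. It is \textbf{$T$-slow} if it is stripped and $\En_H(f)\le\|f\|_H^2/T$.

\defn $H$ is a \textbf{decorated copy} of $G$ if it has the following properties.
\begin{enumerate}
\item Every component of $H$ has at least $M$ vertices, and every connected set $A$ has $\vol(A)\le C(|A|+M)$.
\item For each scale $T$ there is a $V\times V$ matrix $\Pi$ such that, for every $f$ on $H$,
\[
\|Q\Pi f\|\le C\|f\|,\qquad \langle Q\Pi f,LQ\Pi f\rangle\le C\big(\En_H(f)+\|f\|^2/T\big).
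\]
\item With the same $\Pi$, every $T$-slow $f$ satisfies $\langle f,Q^2\Pi f\rangle\ge\|f\|^2/2$.
\end{enumerate}

Integrating property 1 over level sets gives $\|f\|\le\|f\|_H\le C\|f\|$ for stripped $f$. Since $\langle f,Q^2\Pi f\rangle\le\|Qf\|\,\|Q\Pi f\|$, properties 2 and 3 give
\begin{equation}\label{slow}
\|Q\Pi f\|\ge\|f\|/2\quad\text{and}\quad\|Qf\|\ge c\|f\|\qquad\text{for $T$-slow }f.
\end{equation}

\begin{thm}\label{mixthm}
Let $H$ be a decorated copy of $G$.
\begin{enumerate}
\item[(a)] Suppose that $U\subset V(H)$ and $M'=O(M)$ satisfy
\begin{equation}\label{smallsets}
\vol(A)\le M'|\partial_HA|\quad\text{for all connected $A\subset U$ with }|A|<M.
\end{equation}
Then $1/\mu_i(U)\le C(1/\lambda_i+M'^2+\log n)$ for $2\le i\le|U|$. In particular $H$ is connected and $\trel(H)\le C(\trel(G)+M^2)$.
\item[(b)] There is a constant $c_0>0$ such that, if $T$ is a scale and $B\subset V(H)$ satisfies $Q\one_B\le c_0$ on $V$, then simple random walk on $H$ leaves $B$ in expected time at most $C(M^2+T\log n)$ from every starting vertex.
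\end{enumerate}
\end{thm}

We need two lemmas about level sets. The co-area formula and Cauchy--Schwarz give
\begin{equation}\label{coarea}
\sum_\pm\int_0^\infty2t\,|\partial_H\{f_\pm>t\}|\,dt=\sum_\pm\sum_{xy\in E(H)}|f_\pm(x)^2-f_\pm(y)^2|\le2\En_H(f)^{1/2}\|f\|_H .
\end{equation}

\begin{lemma}\label{strip}
Assume \eqref{smallsets}. For every $f$ supported in $U$ there is a stripped $\tilde f$ with $\En_H(\tilde f)\le\En_H(f)$ and $\|f-\tilde f\|_H^2\le2M'\En_H(f)^{1/2}\|f\|_H$.
\end{lemma}

\begin{proof}
Define $\tilde f_\pm\ge0$ by letting $\{\tilde f_\pm>t\}$ be the union of the components of $\{f_\pm>t\}$ that have at least $M$ vertices. These sets decrease in $t$. Put $\tilde f=\tilde f_+-\tilde f_-$. Discarding components only removes boundary edges, so no increment along an edge grows. Also $(f-\tilde f)^2\le f^2-\tilde f^2$, so $\|f-\tilde f\|_H^2$ is at most the integral against $2t\,dt$ of the volume discarded at level $t$. Now apply \eqref{smallsets} and \eqref{coarea}.
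\end{proof}

\begin{lemma}\label{levels}
Let $H$ be connected, and let $u\ge0$ satisfy $\Delta_Hu\le\one_x$ on $\{u>0\}$. Let $A=\{u\ge t\}$ with $t>0$, and suppose $\emptyset\ne A\ne V(H)$. Then $A$ is connected and contains $x$, and the drops of $u$ along the edges of $\partial_HA$ sum to at most $1$.
\end{lemma}

\begin{proof}
The sum of $\Delta_Hu$ over a component of $A$ equals the total drop along its boundary, which is positive. So the component contains $x$, and the sum is at most $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mixthm}]
(a) Let $T$ be the least power of two above $C_1(1/\lambda_i+M'^2+\log n)$, where $C_1$ is a large constant. By \eqref{heat} it is a scale. Suppose that $\En_H(f)\le\|f\|_H^2/(4T)$ on an $i$-dimensional space of functions supported in $U$. For such $f$, Lemma~\ref{strip} gives $\|f-\tilde f\|_H^2\le C_1^{-1/2}\|f\|_H^2$. Hence $\|\tilde f\|_H\ge\|f\|_H/2$ and $\tilde f$ is $T$-slow. By \eqref{slow} and property 2,
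\[
\|Q\Pi f\|\ge\|\tilde f\|/2-C\|f-\tilde f\|\ge c\|f\|_H,\qquad\langle Q\Pi f,LQ\Pi f\rangle\le C\|f\|_H^2/T .
\]
The min-max principle gives $\lambda_i\le C/T$, with $C$ independent of $C_1$. This is a contradiction for large $C_1$. The last assertion follows because, by property 1, \eqref{smallsets} holds with $U=V(H)$ and $M'=CM$.

(b) If $f$ is supported in $B$, then $(Qf)^2\le(Q\one_B)(Qf^2)$, so $\|Qf\|^2\le c_0\|f\|^2$. For small $c_0$, \eqref{slow} shows that no nonzero such $f$ is $T$-slow. Thus $B\ne V(H)$, and
\begin{equation}\label{fast}
\|f\|^2\le T\En_H(f)\quad\text{for every stripped $f$ supported in }B.
\end{equation}
Fix $x\in B$. Let $u$ vanish off $B$ and satisfy $\Delta_Hu=\one_x$ on $B$. The expected exit time from $x$ is $\sum_y\deg_H(y)u(y)=\int_0^\infty\vol\{u>t\}\,dt$. List the values of $u$ as $u_1\ge u_2\ge\cdots$, continuing with zeros. By Lemma~\ref{levels}, consecutive values differ by at most $1$. So the range $t\ge u_M$ contributes at most $CM^2$ to the integral.

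Now let $k=2^jM$ with $j\ge0$, and suppose $z=u_k-u_{2k}>0$. The range $u_{2k}\le t<u_k$ contributes at most $Ckz$. The function $f=\min\{(u-u_{2k})_+,z\}$ is stripped by Lemma~\ref{levels}. It is a nondecreasing $1$-Lipschitz function of $u$, so $\En_H(f)\le\langle f,\Delta_Hu\rangle=z$. Since $\|f\|^2\ge kz^2$, \eqref{fast} gives $kz\le T$. There are $O(\log n)$ values of $j$.
\end{proof}

\section{Percolation preliminaries}\label{s:prelim}

A configuration of \emph{intensity} $b$ contains each edge $e$ independently with probability $1-e^{-bP_e}$, and from now on $\pr_b$ denotes its law. Intensities add under independent unions. Let $\beta$ be the intensity corresponding to $p$, and put
\[
\eps_0=a/20,\qquad\beta_0=(1-a)\beta,\qquad\beta_1=\beta-10\eps_0,\qquad\beta_2=\beta-5\eps_0 .
\]
By \eqref{super}, $\beta\le\bar\beta:=2/a^2$. Intensity is a convex function of $p$, so for every fixed $k$ and large $n$,
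\begin{equation}\label{local}
\pr_{\beta_0}(|\Cl_o|\ge k)\ge a/2 .
\end{equation}
This forces $\beta_0\ge1$, since otherwise $\ex|\Cl_o|\le2$. Hence $\beta_0\le\beta-20\eps_0$. We write $\Cl_S$ for the union of the clusters that meet $S$, and $K_m$ for the union of the clusters with at least $m$ vertices.

A \emph{walk} of length $|\gamma|=\ell$ is a sequence $\gamma=(x_0,\dots,x_\ell)$ of positive \emph{weight} $P(\gamma)=\prod_iP(x_{i-1},x_i)$. Its set of edges is $E(\gamma)$; holding steps contribute no edge. Put $p_\eps=1-e^{-\eps/(2d)}$, so that $P_e/p_\eps\le2/\eps$ for $0<\eps\le1$.

\begin{lemma}\label{walks}
If $F\subset E$ has maximum degree at most $k$, then the sum of $P(\gamma)p_\eps^{-|E(\gamma)\cap F|}$ over the walks of length $\ell$ that visit a given vertex is at most $(\ell+1)(1+2k/\eps)^\ell$.
\end{lemma}

\begin{proof}
Divide the entries of $P$ corresponding to $F$ by $p_\eps$. The resulting symmetric matrix has row sums at most $1+2k/\eps$. Fix the time of the visit and sum outwards in both directions.
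\end{proof}

Let $X$ be a function of one or two independent configurations, of total intensity at most $\beta$. Write $D_eX$ for the change in $X$ when $e$ is added to one of them. Hypotheses on $D_eX$ are always required for all values of the configurations, and separately for each choice of the one receiving $e$. For matrices, $\|\cdot\|$ is the operator norm and $\preceq$ is the positive semidefinite order.

\begin{lemma}\label{freedman}
Let $X$ take values in the symmetric $N\times N$ matrices, with $\|D_eX\|\le R$ and $\|\sum_eP_e(D_eX)^2\|\le v$. Then
\[
\pr(\|X-\ex X\|>t)\le2N\exp\big(-t^2/(2\beta v+2Rt)\big).
\]
If $N=1$, then also $\Var X\le\beta v$.
\end{lemma}

\begin{proof}
Run $m$ independent trials, each adding at most one edge. A trial adds $e$ to a configuration of intended intensity $b$ with probability $bP_e/m$. As $m\to\infty$ the law of the result converges to the required one. An increment of the Doob martingale of $X$ is $Y$ minus its mean given the past, where $Y$ is the effect of the current trial on $X$, averaged over the later trials. It has norm at most $2R$. Since squaring is operator convex, its conditional second moment is $\preceq(\beta v/m)I$. This gives the variance bound. The matrix Freedman inequality~\cite{Tropp} states that a martingale started at $0$, with increments of norm at most $R'$ and predictable quadratic variation of norm at most $v'$, has largest eigenvalue at least $t$ with probability at most $N\exp(-t^2/(2v'+2R't/3))$. Apply it with both signs.
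\end{proof}

Adding $e$ enlarges $K_m$ by a set $N_e$, and
\begin{equation}\label{Ne}
|N_e|\le2m,\qquad\sum_eP_e\one\{y\in N_e\}\le m\quad(y\in V).
\end{equation}
The second bound holds because $e$ must meet the cluster of $y$, which has fewer than $m$ vertices. By Cauchy--Schwarz and Lemma~\ref{freedman}, every $g:V\to\mathbb R$ satisfies
\begin{equation}\label{var}
\Var\sum_{x\in K_m}g(x)\le2\beta m^2\|g\|^2 .
\end{equation}

For a $V\times V$ matrix $w$, let $|w|$ be its entrywise absolute value and $[w]$ the largest row or column sum of $|w|$.

\defn A matrix $w$ depending on the configurations is \textbf{$\Lambda$-stable} if always
\[
[w]\le\Lambda,\qquad\sum_{x,y}|D_ew(x,y)|\le\Lambda\quad(e\in E),\qquad\Big[\sum_eP_e|D_ew|\Big]\le\Lambda .
\]

Stability constants add under sums, and are not increased by transposing or by passing to $|w|$. The identity $D_e(ww')=(D_ew)w'+wD_ew'+(D_ew)(D_ew')$ shows that the product of a $\Lambda$-stable and a $\Lambda'$-stable matrix is $3\Lambda\Lambda'$-stable. By \eqref{Ne}, $\diag(\one_{K_m})$ is $2m$-stable. Moreover, for a configuration $\omega$ and $T\ge1$,
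\begin{equation}\label{stableheat}
e^{-t\Delta_\omega}\text{ is $(4t+1)$-stable},\qquad(\Delta_\omega+1/T)^{-1}\text{ is $5T^2$-stable}.
\end{equation}
To see this, let $e=yz\notin\omega$ and $v_e=\one_y-\one_z$. Then
\[
D_ee^{-t\Delta_\omega}=-\int_0^te^{-u\Delta_\omega}v_ev_e^{\top}e^{-(t-u)\Delta_{\omega\cup e}}\,du .
\]
The exponentials are doubly stochastic. So the absolute values of all the entries sum to at most $4t$, and those in row $x$ sum to at most $2\int_0^te^{-u\Delta_\omega}(x,\{y,z\})\,du$. Summing the latter against $P_e$ gives at most $t$. Columns follow by symmetry. For the resolvent, integrate against $e^{-t/T}dt$.

\begin{lemma}\label{conc}
Let $T$ be a scale and let $w$ be $T^{10}$-stable. With probability at least $1-n^{-2}$, we have $\|Q(w-\ex w)\one\|_\infty\le1/T$ and, if $w$ is symmetric, $\|Q(w-\ex w)Q\|\le1/T$.
\end{lemma}

\begin{proof}
By \eqref{heat}, all entries of $Q$ are at most $CT^{-50}$. Let $g_e=|D_ew|\one$. For $X=(Qw\one)(x)$ we have $|D_eX|\le Qg_e(x)\le CT^{-40}$ and $\sum_eP_eQg_e(x)\le T^{10}$.

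For $X=QwQ$ with $w$ symmetric, $\pm D_eX\preceq Y_e:=Q\diag(g_e)Q$. Hence $D_eX=Y_e^{1/2}SY_e^{1/2}$ for some symmetric $S$ with $\|S\|\le1$, and so $(D_eX)^2\preceq\|Y_e\|Y_e$. Here $\|Y_e\|\le\operatorname{tr}Y_e\le CT^{-40}$ and $\sum_eP_eY_e\preceq T^{10}I$.

In both cases Lemma~\ref{freedman} applies with $R=CT^{-40}$ and $v=CT^{-30}$. The total failure probability is at most $4n\exp(-cT^{28})$, and $T\ge\log n$.
\end{proof}

\section{Exploration processes}\label{s:explore}

This section and the next prove the following structure theorem. Let $\omega$ have intensity $\beta$, and let $K$ be the subgraph of $\omega$ on the vertex set $K_M$.

\begin{thm}\label{structure}
A.a.s.\ $K$ is a decorated copy of $G$.
\end{thm}

We first show that a connected set with few open boundary edges can also be cut off cheaply in $G$. Add a \emph{ghost} vertex $\gh$, joined to each $x\in V$ by an edge $e$ of weight $P_e=P(x,\gh)=h$, where $0<h\le1$. Configurations extend to these edges by the rule of Section~\ref{s:prelim}. Walks, boundaries and the sets $\Cl_S$ continue to refer only to the edges of $G$. For disjoint sets $A\subset V$ and $R$, put
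\[
\cut(A,R)=\min\{P(U,V\setminus U):A\subset U\subset V\setminus R\}.
\]

Fix $0<\eps\le1$ and intensities $b\ge1$ and $b'\in[b+3\eps,\beta]$. Put $\delta(\eps)=(\eps/200)^{2\bar\beta/\eps}$. In the next two lemmas we assume that, for some $1\le r\le\sqrt n$,
\begin{equation}\label{seed}
\pr_b(S\text{ is not connected to }\gh)\le\delta(\eps)\quad\text{for all $S\subset V$ with }|S|\ge r.
\end{equation}
Let $\omega_0,\zeta,\xi$ be independent, of intensities $b,\eps,\eps$. For $A\subset V$, delete $A$, and let $R_0(A)$ and $R_1(A)$ be the clusters of $\gh$ in what remains of $\omega_0$ and of $\omega_0\cup\zeta\cup\xi$ respectively. Put $\Psi(A)=P(A,R_1(A)\cap V)$.

The next lemma and its proof follow \cite[Proposition 2.1]{DERST}. There the exploration is started from fully open balls. We start it from short open walks, whose cost does not depend on $d$.

\begin{lemma}\label{touches}
There is $c_1\ge\exp(-C(r/\eps)^2)$ such that, for every $A\subset V$ and every integer $t\ge0$,
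\[
\pr\big(\Psi(A)\ge t/20\mid R_0(A)\big)\ge\tfrac12e^{-\eps t/50}\quad\text{on the event }t\le c_1\cut(A,R_0(A)).
\]
\end{lemma}

\begin{proof}
Assume $t\ge1$, and put $\eps'=\eps/200$. We grow a set $R\subset R_1(A)$, starting from $R_0(A)$, in at most $t$ steps. Write $W=V\setminus(A\cup R)$. At the start of each step, $\omega_0$ is unexposed on the edges inside $W$, and $\xi$ is unexposed on the edges meeting $W$. We stop if $P(A,R\cap V)\ge t/20$, or if a step fails.

\emph{Types.} For $S\subset W$, let $X(S)$ be the set of vertices joined to $S$ by $\omega_0$ inside $W$. In a fresh configuration of intensity $b$, the set $S$ is cut off from $\gh$ if all edges from $X(S)$ to $A\cup R$ are closed. So if $|S|\ge r$, Harris' inequality and \eqref{seed} give
\[
\ex e^{-bP(X(S),A)}\ \ex e^{-bP(X(S),R)}\le\delta(\eps).
\]
One factor is at most $\delta(\eps)^{1/2}$. By Jensen's inequality,
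\begin{equation}\label{type}
\ex e^{-\eps P(X(S),Y)}\le\eps'
\end{equation}
for $Y=A$ or for $Y=R$. The left side is the probability that no edge of $\xi$ joins $X(S)$ to $Y$.

By \eqref{heat}, in $\ell_0\le n$ steps of the lazy walk the expected number of pairs of times with equal positions is at most $C\ell_0$. By Markov's inequality and Cauchy--Schwarz, we can therefore choose $\ell_0\le Cr$ so that the walk visits at least $r$ vertices with probability at least $1/2$. Run it from $x\in V$ for $\ell_0$ steps, stopping as soon as it is in $A\cup R$. For $Y\in\{A,R\}$, say that the stopped walk has \emph{type $Y$} if it ends in $Y$, or if it stays in $W$ and its vertex set satisfies \eqref{type}. It has at least one type with probability at least $1/2$.

\emph{Candidates.} Let $U$ be the set of $x$ from which type $A$ has probability at least $1/4$. Then $A\subset U\subset V\setminus R$, and from every $y\in V\setminus U$ type $R$ has probability at least $1/4$. A \emph{candidate} is the concatenation of a reversed walk of type $A$ from $x$, an edge $xy$, and a walk of type $R$ from $y$. Here $x\in U$, $y\in V\setminus U$ and $(x,y)\notin A\times R$. A candidate has length at most $\ell=2\ell_0+1$ and arises in at most $\ell$ ways. Its part in $W$ is a nonempty subwalk. The total weight of the candidates is at least
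\begin{equation}\label{supply}
\big(\cut(A,R_0(A))-t\big)/(16\ell).
\end{equation}

\emph{Tests.} Put $\kappa=\frac12(\ell+1)^{-3}(1+2\ell/\eps)^{-\ell}$. Once and for all, give each walk $\gamma$ of length at most $\ell$ an independent coin with success probability $\kappa P(\gamma)p_\eps^{-|E(\gamma)|}$, which is at most $1$. Call $\gamma$ \emph{active} if its coin succeeds and $E(\gamma)\subset\zeta$. This has probability $\kappa P(\gamma)$. We learn about $\zeta$ only by testing whether walks are active. We never test a walk twice, and never test one that shares a vertex with a walk already found active.

We claim that each test of a walk $\gamma$ succeeds with conditional probability at least $\kappa P(\gamma)/2$. Conditioning on the earlier successes leaves a product measure $\pr'$. Let $\mathcal N_1$ be the event that the earlier failed walks which meet $\gamma$ are inactive, and $\mathcal N_2$ the same event for the other failed walks. Then $\mathcal N_2$ is independent of $\mathcal A=\{\gamma\text{ is active}\}$. By Harris' inequality for $\pr'(\cdot\mid\mathcal A)$,
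\[
\pr'(\mathcal A\mid\mathcal N_1\cap\mathcal N_2)\ge\pr'(\mathcal A)\,\pr'(\mathcal N_1\mid\mathcal A\cap\mathcal N_2)\ge\kappa P(\gamma)\,\pr'(\mathcal N_1\mid\mathcal A).
\]
Let $F$ consist of the edges of $\gamma$ and of the earlier successes. It has maximum degree at most $\ell$. Under $\pr'(\cdot\mid\mathcal A)$, a failed walk $\gamma'$ is active with probability $\kappa P(\gamma')p_\eps^{-|E(\gamma')\cap F|}$. Lemma~\ref{walks} and the choice of $\kappa$ give $\pr'(\mathcal N_1\mid\mathcal A)\ge1/2$, which proves the claim.

\emph{One step.} Test permitted candidates until one is active or the weight tested in this step reaches $w_0=2\kappa^{-1}\log(1/\eps')$. Each step tests weight at most $w_0+1$, and its active walk forbids further weight at most $(\ell+1)^3$. By \eqref{supply}, we do not run out of candidates in $t$ steps if
\[
1/c_1=1+16\ell\big(w_0+1+(\ell+1)^3\big).
\]
This $c_1$ satisfies the stated bound. With probability at least $1-\eps'$ we find an active candidate. Let $S$ be its set of vertices in $W$. Expose $X=X(S)$ and the edges of $\xi$ between $X$ and $A\cup R$. The set $X$ is connected in $\omega_0\cup\zeta$. By the definition of types, with probability at least $1-2\eps'$ it is joined by edges of $\zeta\cup\xi$ to both $A$ and $R$. In that case the step succeeds and we replace $R$ by $R\cup X$. The required edges remain unexposed.

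Let $N$ be the number of edges of $\zeta\cup\xi$ between $A$ and $R_1(A)\cap V$. Each successful step contributes a new one. So with probability at least $(1-3\eps')^t\ge e^{-\eps t/50}$, either $\Psi(A)\ge t/20$ or $N\ge t$. Given all edges not meeting $A$, the variable $N$ is dominated by a Poisson variable of mean $2\eps\Psi(A)$. Hence the event $\{N\ge t,\ \Psi(A)<t/20\}$ has conditional probability at most $(e/10)^t\le\frac12e^{-\eps t/50}$.
\end{proof}

Let $\omega'=\omega_0\cup\zeta\cup\xi\cup\chi$, where $\chi$ is independent and has intensity $b'-b-2\eps\ge\eps$. Call $A\subset V$ \emph{$S$-connected} if $S\subset A$ and every component of $\omega'$ restricted to $A$ meets $S$. The next proof combines a sprinkling inequality of Hutchcroft~\cite{H}, used as in~\cite{DERST}, with Pete's idea of closing the boundary of a set~\cite[Appendix]{CP}.

\begin{lemma}\label{cuts}
There is $c_*\ge\exp(-C(r/\eps)^2)$ such that, for all nonempty $S\subset V$ and all $j,k,\tau\ge0$, the probability that some $S$-connected $A$ has $|A|\le j$, $|\partial_{\omega'}A|\le k$ and $\cut(A,R_0(A))\ge\tau$ is at most $3h^{-k}\exp(Chj-c_*\tau)$.
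\end{lemma}

\begin{proof}
Let $\mathcal I_A$ be the event that $A$ is $S$-connected and no edge of $\omega'$ leaves it, including ghost edges. These events are disjoint. We first show that
\begin{equation}\label{sprinkle}
\sum_A\pr(\mathcal I_A)\,\pr(\Psi(A)\ge y)\le e^{-\eps y}\qquad(y\ge0).
\end{equation}
The two events in each term are independent. On $\mathcal I_A$, the set $R_1(A)$ is the full cluster $R$ of $\gh$ in $\omega_0\cup\zeta\cup\xi$. Expose $R$, and then the set $A'$ of vertices joined to $S$ by $\omega'$ outside $R$. The left side of \eqref{sprinkle} is the probability that $S\cap R=\emptyset$, that $P(A',R\cap V)\ge y$, and that no edge of $\chi$ joins $A'$ to $R$. These last edges are unexposed, so \eqref{sprinkle} follows.

Now fix $A$ with $|A|\le j$. Its inner edges, its boundary edges, its ghost edges and the edges avoiding it are independent. If $p'\le p$ is the edge probability of $\omega'$ on $G$, then
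\[
\pr(|\partial_{\omega'}A|\le k)\le h^{-k}(1-p'+hp')^{|\partial A|}\le h^{-k}e^{Chj}\,\pr(\partial_{\omega'}A=\emptyset).
\]
The probability that $A$ has no open ghost edge is at least $e^{-\beta hj}$. With $t=\lfloor c_1\tau\rfloor$, Lemma~\ref{touches} gives
\[
\pr\big(\cut(A,R_0(A))\ge\tau\big)\le2e^{\eps t/50}\,\pr(\Psi(A)\ge t/20).
\]
A union bound over $A$ and \eqref{sprinkle} now bound the required probability by $2h^{-k}e^{Chj}e^{\eps t/50-\eps t/20}$. Take $c_*=0.03\,\eps c_1$.
\end{proof}

Put $n_*=\lfloor n^{3/4}\rfloor$. We record a consequence that does not mention the ghost. Suppose that
\begin{equation}\label{seed2}
\pr_b(|\Cl_S|<k)\le\delta(\eps)/2\ \text{ whenever }|S|\ge r,\qquad\text{and}\qquad e^{-\sqrt k}\le\delta(\eps)/2 .
\end{equation}
Then for every nonempty $S$ and every $1\le j\le\min\{k^2,n_*\}$,
\begin{equation}\label{anchored}
\pr_{b'}\big(\text{some $S$-connected $A$ has }|A|=j,\ |\partial_{\omega'}A|\le j^{0.7}\big)\le6\exp\big(Cj^{3/4}-c_*\Phi(j)\big).
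\end{equation}
Indeed, take $h=j^{-1/4}\ge k^{-1/2}$, so that \eqref{seed2} implies \eqref{seed}. With probability at least $1/2$, independently of the edges of $G$, the ghost has at least $2j$ neighbours in $\omega_0$. In that case $\cut(A,R_0(A))\ge\Phi(j)$ for all $A$ of size $j$, and Lemma~\ref{cuts} applies.

Iterating \eqref{anchored} turns the local assumption \eqref{local} into a statement about large clusters.

\begin{lemma}\label{large}
For every $S\subset V$ we have $\pr_{\beta_1}(|\Cl_S|<n_*)\le Ce^{-\sqrt{|S|}}$.
\end{lemma}

\begin{proof}
We first show that for every $r$ there is $k(r)$ with the following property: if \eqref{seed2} holds with $b=\beta_0$, $\eps=\eps_0$ and some $k\ge k(r)$, then the lemma holds with a constant depending on $r$.

For $i\ge1$ put $\eps_i=\eps_0/i^2$, $b_i=\beta_0+3(\eps_1+\dots+\eps_i)\le\beta_1$ and $k_i=\min\{k^{2^i},n_*\}$. We prove by induction that, for a suitable $r_0=r_0(r)$,
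\begin{equation}\label{induct}
\pr_{b_i}(|\Cl_S|<k_i)\le\sum_{|S|\le j<k_i}e^{-j^{3/4}}\quad\text{whenever }|S|\ge r_0 .
\end{equation}
The set $\Cl_S$ is $S$-connected and has no open boundary edge, and $\Phi(j)\ge\frac a2j^{1-\eta}$. So the case $i=1$ follows from \eqref{anchored} if $r_0$ is large.

Suppose that \eqref{induct} holds and $k_i<n_*$. Since $\log(1/\delta(\eps_{i+1}))\le Ci^3$, condition \eqref{seed2} holds with $b_i$, $\eps_{i+1}$, $k_i$ and $r_0+Ci^6$ in place of $b$, $\eps$, $k$ and $r$. The corresponding constant satisfies $\log(1/c_*)\le Cr_0^2i^{16}$. As $\log k_i=2^i\log k$, we have $c_*\ge k_i^{-1/10}$ for every such $i$ once $k(r)$ is large. Then \eqref{anchored} gives $\pr_{b_{i+1}}(|\Cl_S|=j)\le e^{-j^{3/4}}$ for $k_i\le j<k_{i+1}$. Monotonicity handles the event $|\Cl_S|<k_i$, and the induction is complete. When $k_i$ reaches $n_*$, \eqref{induct} gives the lemma.

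It remains to find a bounded $r$ from which to start. Write $\delta=\delta(\eps_0)$ and work at intensity $\beta_0$. By \eqref{local}, \eqref{var} and Chebyshev's inequality, for each fixed $j$ there is $r(j)$ such that $\pr(|S\cap K_j|<a|S|/4)\le\delta/4$ when $|S|\ge r(j)$. Choose constants $j_1<j_2<\cdots$ with $e^{-\sqrt{j_1}}\le\delta/2$ and $j_{i+1}\ge k(r(j_i))$. Some $i\le\lceil16/(a\delta)\rceil$ has $\pr(j_i\le|\Cl_o|<j_{i+1})\le a\delta/16$. For this $i$, Markov's inequality gives $\pr(|S\cap K_{j_i}\setminus K_{j_{i+1}}|\ge a|S|/4)\le\delta/4$. So \eqref{seed2} holds with $r=r(j_i)$ and $k=j_{i+1}$.
\end{proof}

\defn In a given configuration, a \textbf{trap} is a connected set $A$ with $|A|\le n_*$ and fewer than $\vol(A)^{2/3}$ open boundary edges. Let $\sigma_x$ be the largest volume of a trap containing $x$, or $0$ if there is none.

\begin{lemma}\label{traps}
At each of the intensities $\beta_2$ and $\beta$, we have $\pr(\sigma_x\ge v)\le Ce^{-\sqrt v}$. Moreover a.a.s.\ every connected set has $\vol(A)\le C(|A|+\log n)$, and no trap has $M$ or more vertices.
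\end{lemma}

\begin{proof}
At most $(ed)^{j-1}$ subtrees of $G$ with $j$ vertices contain $x$, and each is open with probability at most $p^{j-1}$. The number of other open edges meeting such a tree is dominated by a Poisson variable of mean $\beta j$. So $x$ lies in a connected set of size $j$ and volume at least $v$ with probability at most $e^{Cj-v/2}$. A union bound gives the assertion about volumes.

By Lemma~\ref{large}, \eqref{seed2} holds with $b=\beta_1$, $\eps=\eps_0$, $k=n_*$ and a constant $r$. So for $j\le n_*$, the vertex $x$ lies in a connected set of size $j$ with at most $j^{0.7}$ open boundary edges with probability at most $Ce^{-c\Phi(j)}$. A trap of large volume $v$ and size $j$ has either $j\le cv$, or $j>cv$ and $v^{2/3}\le j^{0.7}$. The first estimate handles the former case and the second the latter, which gives the tail of $\sigma_x$. Finally, when the volume bound holds, a trap of size $j\ge M$ has at most $j^{0.7}$ open boundary edges. Such a set exists with probability at most $Cn^2e^{-c\Phi(M)}$, which is $o(1)$ if $C_0$ is large.
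\end{proof}

\section{Comparison of the Dirichlet forms}\label{s:compare}

Fix a scale $T$. Write $\omega=\omega_0\cup\zeta$, where $\omega_0$ and $\zeta$ are independent, of intensities $\beta_2$ and $\eps=5\eps_0$. Let $K'$ be the set $K_T$ of the configuration $\omega_0$.

From $x\in V$, run $s$ independent lazy walks in $G$, the $j$th having length $\ell_j=\lceil j^{1/10}\rceil$. Select the first one that ends in $K'$, or the last one if none does. Given $\omega_0$, let $\nu_x$ be the law of the selected walk and $\Pi(x,\cdot)$ the law of its endpoint. Let $q_j(x)$ be the probability, given $\omega_0$, that the first $j-1$ walks end outside $K'$. Then $\Pi$ is a stochastic matrix, and
\begin{equation}\label{Pi}
\Pi(x,z)\le\sum_{j=1}^sq_j(x)P^{\ell_j}(x,z).
\end{equation}
In particular its column sums are at most $s$.

\begin{lemma}\label{basic}
We have $\ex q_j(x)\le Ce^{-c\sqrt j}$ for $j\le s+1$, and $\|\ex\,\Pi\Pi^\top\|\le C$. The matrix $\Pi$ is $T^2$-stable.
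\end{lemma}

\begin{proof}
Let $j\le s$. By \eqref{heat}, for $j/2<i\le j$ the $i$th endpoint repeats an earlier one with conditional probability at most $C/j$. So the first $j$ endpoints form a set $S$ of size at least $j/4$, except with probability at most $2^j(C/j)^{j/4}\le Ce^{-j}$. If $S$ misses $K'$, then $|\Cl_S|\le sT<n_*$ in $\omega_0$. The first assertion now follows from Lemma~\ref{large}. By \eqref{Pi} and Cauchy--Schwarz, the symmetric nonnegative matrix $\ex\,\Pi\Pi^\top$ has row sums at most $(\sum_jCe^{-c\sqrt j})^2$. This gives the second.

Let $S_x$ be the set of all $s$ endpoints, and let $N_e$ be as in \eqref{Ne} with $m=T$. With probabilities taken over the walks,
\[
|D_e\Pi(x,z)|\le\pr(z\in S_x,\ S_x\cap N_e\ne\emptyset).
\]
The sum of this over $x$ and $z$ is at most $2s^2T$. Its sum against $P_e$ is at most $sT\,\pr(z\in S_x)$, which has row and column sums at most $s^2T$.
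\end{proof}

The next estimate is the usual bound on resistance in terms of isoperimetry; compare~\cite{BK,LMS}. Put $\rho(x)=(\Delta_{\omega_0}+1/T)^{-1}(x,x)$, so that $\rho(x)\le T$.

\begin{lemma}\label{resist}
If $x\in K'$, then $\rho(x)\le C(1+\sigma_x)$, where $\sigma_x$ is computed in $\omega_0$.
\end{lemma}

\begin{proof}
The function $u=(\Delta_{\omega_0}+1/T)^{-1}\one_x$ is nonnegative, is supported on the cluster of $x$, and has sum $T$. For $1<t\le u(x)$, the set $A_t=\{u\ge t\}$ has fewer than $T$ vertices, so Lemma~\ref{levels} applies to it. If it has $k$ open boundary edges, then $u$ drops by at most $2/k$ along at least half of them. Hence $\vol(A_{t-2/k})\ge\vol(A_t)+k/2$.

Start from $t=u(x)$ and repeat this step until $t\le1$. The steps taken at volume at most $\sigma_x$ lower $t$ by at most $2\sigma_x$ in total. At volumes in $[v,2v)$ with $v>\sigma_x$ we have $k\ge v^{2/3}$. So there are at most $2v^{1/3}+1$ such steps, and they lower $t$ by at most $6v^{-1/3}$. Sum over dyadic ranges.
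\end{proof}

We can now compare the Dirichlet forms in expectation.

\begin{lemma}\label{annealed}
Let $w=\Pi(\Delta_\omega+1/T)^{-1}\Pi^\top$. Then $\|L^{1/2}(\ex w)L^{1/2}\|\le C$.
\end{lemma}

\begin{proof}
It suffices to show that $\ex\langle L\phi,wL\phi\rangle\le C\langle\phi,L\phi\rangle$ for each fixed $\phi:V\to\mathbb R$. We use the formula
\begin{equation}\label{dual}
\langle L\phi,wL\phi\rangle=\sup\big\{\langle L\phi,\Pi f\rangle^2:\En_\omega(f)+\|f\|^2/T\le1\big\}.
\end{equation}
For a walk $\gamma=(x_0,\dots,x_\ell)$, put $v_\gamma=\one_{x_0}-\one_{x_\ell}$ and
\[
J(\gamma)=\frac12\sum_{i=1}^\ell P(x_{i-1},x_i)\big(\phi(x_{i-1})-\phi(x_i)\big)\,\nu_{x_{i-1}}(x_{i-1},\dots,x_0)\,\nu_{x_i}(x_i,\dots,x_\ell).
\]
Expanding $\langle L\phi,\Pi f\rangle=\frac12\sum_{x,y}P(x,y)(\phi(x)-\phi(y))(\Pi f(x)-\Pi f(y))$ shows that it equals $\sum_\gamma J(\gamma)\langle v_\gamma,f\rangle$. Put $Z_\gamma=p_\eps^{-|E(\gamma)|}\one\{E(\gamma)\subset\zeta\}$. These variables are independent of $\omega_0$. They have mean $1$, and $\ex Z_\gamma Z_{\gamma'}=p_\eps^{-k(\gamma,\gamma')}$, where $k(\gamma,\gamma')=|E(\gamma)\cap E(\gamma')|$. Split the sum as
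\[
\langle L\phi,\Pi f\rangle=\sum_\gamma J(\gamma)Z_\gamma\langle v_\gamma,f\rangle+\langle\psi,f\rangle,\qquad\psi=\sum_\gamma J(\gamma)(1-Z_\gamma)v_\gamma .
\]
Only walks open in $\omega$ contribute to the first term, and $|\langle v_\gamma,f\rangle|$ is at most the sum of the absolute increments of $f$ over $E(\gamma)$. For the second term we use $\En_{\omega_0}\le\En_\omega$. Write $\|g\|_*^2=\langle g,(\Delta_{\omega_0}+1/T)^{-1}g\rangle$. By Cauchy--Schwarz, \eqref{dual} is at most
\[
2\sum_{e\in E}\Big(\sum_{\gamma:\,e\in E(\gamma)}|J(\gamma)|Z_\gamma\Big)^2+2\|\psi\|_*^2 .
\]
Average over $\zeta$. Only pairs of walks sharing an edge contribute to either term, because otherwise $1-Z_\gamma$ and $1-Z_{\gamma'}$ are independent and centred. Thus
\begin{equation}\label{pairs}
\ex\big[\langle L\phi,wL\phi\rangle\mid\omega_0\big]\le4\sum_{k(\gamma,\gamma')\ge1}Y_\gamma Y_{\gamma'}\,p_\eps^{-k(\gamma,\gamma')},\qquad Y_\gamma=|\gamma|\,|J(\gamma)|\,(1+\|v_\gamma\|_*).
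\end{equation}

Next we average over $\omega_0$. For a walk $\alpha$ from $x$ to $z$, we claim that
\begin{equation}\label{fourth}
\big\|\nu_x(\alpha)\big(1+\rho(z)^{1/2}\big)\big\|_{L^4(\pr)}\le Ce^{-c|\alpha|^5}P(\alpha).
\end{equation}
On the event $z\in K'$, use $\nu_x(\alpha)\le P(\alpha)\sum_{j:\ell_j=|\alpha|}q_j(x)$. Each $j$ here exceeds $(|\alpha|-1)^{10}$, and $\|q_j(x)\|_{L^8}\le Ce^{-c\sqrt j}$ by Lemma~\ref{basic}. By Lemmas~\ref{traps} and~\ref{resist}, $\rho(z)\one\{z\in K'\}$ has bounded fourth moment, so H\"older's inequality gives the bound. On the event $z\notin K'$, only the last walk can have been selected. So $\nu_x(\alpha)\le q_s(x)P(\alpha)\one\{|\alpha|=\ell_s\}$, and the bound $\rho(z)\le T\le s^{100}$ is enough. This proves \eqref{fourth}.

Let $g(\gamma)=\sum_i|\phi(x_{i-1})-\phi(x_i)|$. Since $1+\|v_\gamma\|_*\le(1+\rho(x_0)^{1/2})(1+\rho(x_\ell)^{1/2})$, \eqref{fourth} gives
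\[
\|Y_\gamma\|_{L^2(\pr)}\le Ce^{-c|\gamma|^5}P(\gamma)g(\gamma).
\]
Using $2g(\gamma)g(\gamma')\le g(\gamma)^2+g(\gamma')^2$, we bound the expectation of \eqref{pairs} by
\[
C\sum_\gamma e^{-c|\gamma|^5}P(\gamma)g(\gamma)^2\sum_{\gamma':\,k(\gamma,\gamma')\ge1}e^{-c|\gamma'|^5}P(\gamma')\,p_\eps^{-k(\gamma,\gamma')} .
\]
If $|\gamma|=\ell$, then Lemma~\ref{walks} with $F=E(\gamma)$ bounds the inner sum by
\[
\sum_{m\ge1}e^{-cm^5}(\ell+1)(m+1)(C\ell)^m\le Ce^{C\ell^2}.
\]
Finally, $\sum_{|\gamma|=\ell}P(\gamma)g(\gamma)^2\le2\ell^2\langle\phi,L\phi\rangle$ by Cauchy--Schwarz. The sum over $\ell$ converges.
\end{proof}

It remains to show that smoothing does not destroy slow functions. We first prove a version for sets. Put $\Gamma=Q^2\Pi$, a stochastic matrix with column sums at most $s$.

\begin{lemma}\label{escape}
A.a.s., for every scale $T$ and every set $A$ that is connected in $\omega$ and has $|A|\ge M$,
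\[
\Gamma(A,V\setminus A)\le T^{-0.07}|A|+T^{0.37}|\partial_\omega A| .
\]
\end{lemma}

\begin{proof}
If $|A|\le T^{1.1}$, then by Lemma~\ref{traps} we may assume $|\partial_\omega A|\ge|A|^{2/3}$. Then $\Gamma(A,V\setminus A)\le|A|\le T^{0.37}|\partial_\omega A|$.

For larger sets, add a ghost with $h=T^{-1/10}$. By Lemma~\ref{large}, \eqref{seed} holds with $b=\beta_2$, with $\eps_0$ in place of $\eps$, and with a constant $r$. Apply Lemma~\ref{cuts} with $b'=\beta$, and take a union bound over singletons $S$ and over $j$ and $k$. With probability at least $1-n^{-3}$, every connected $A$ satisfies
\[
\cut(A,R_0(A))\le C\big(h|A|+\log(1/h)|\partial_\omega A|+\log n\big).
\]
Let $\ex_\gh$ denote expectation over the ghost edges alone. Since $\cut\le n$, Markov's inequality shows that, with probability at least $1-n^{-2}$, the same bound (with a larger $C$) holds for $\ex_\gh\cut(A,R_0(A))$ for all connected $A$. Next, $\ex\,\Pi(x,V\setminus K')=\ex q_{s+1}(x)\le1/T$. Lemma~\ref{conc}, applied to $\Pi\diag(\one_{V\setminus K'})$, shows that $\Gamma(x,V\setminus K')\le2/T$ for all $x$, with probability at least $1-n^{-2}$. We assume that these events hold at all scales.

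Fix $A$ and write $R_0=R_0(A)\cap V$. We cover $V\setminus A$ by three sets. The first is $V\setminus K'$, which contributes at most $2|A|/T$.

The second is $R_0$. By stationarity, $P^t(U,V\setminus U)\le tP(U,V\setminus U)$ for all $U$. So \eqref{Pi} gives $\Gamma(A,R_0)\le3s^2\cut(A,R_0)$.

The third is $K'\setminus(A\cup R_0)$. A cluster $X$ of $\omega_0-A$ lies outside $R_0$ with probability at most $e^{-h|X|}$. Those $X\subset K'$ that are entire clusters of $\omega_0$ have at least $T$ vertices, so their expected contribution is at most $e^{-hT}|A|$. There are at most $|\partial_\omega A|$ others. Each contributes at most $s|X|e^{-h|X|}\le s/h$ in expectation.

Adding the contributions and applying $\ex_\gh$, we obtain
\[
\Gamma(A,V\setminus A)\le Cs^2\big(h|A|+|\partial_\omega A|/h+\log n\big)\le C\big(T^{-0.08}|A|+T^{0.12}|\partial_\omega A|+T^{1.02}\big).
\]
This is enough when $|A|>T^{1.1}$.
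\end{proof}

\begin{proof}[Proof of Theorem~\ref{structure}]
Property 1 follows from the definition of $K$ and Lemma~\ref{traps}.

By Lemma~\ref{basic} and \eqref{stableheat}, both $\Pi\Pi^\top$ and the matrix $w$ of Lemma~\ref{annealed} are $T^{10}$-stable. The matrix $Q$ is a contraction and commutes with $L$. So Lemmas~\ref{conc}, \ref{basic} and~\ref{annealed} show that a.a.s., at every scale,
\[
\|Q\Pi\|^2=\|Q\Pi\Pi^\top Q\|\le C,\qquad\|L^{1/2}Q\Pi(\Delta_\omega+1/T)^{-1/2}\|^2=\|L^{1/2}QwQL^{1/2}\|\le C .
\]
This is property 2.

For property 3, let $f$ be $T$-slow and put
\[
\mathcal S=\sum_\pm\sum_{x,z}\Gamma(x,z)\big(f_\pm(x)^2-f_\pm(z)^2\big)_+=\sum_\pm\int_0^\infty2t\,\Gamma\big(\{f_\pm>t\},\{f_\pm\le t\}\big)\,dt .
\]
Apply Lemma~\ref{escape} to each component of each level set, and then \eqref{coarea}. This gives
\[
\mathcal S\le T^{-0.07}\|f\|^2+2T^{0.37-0.5}\|f\|_K^2\le2T^{-0.07}\|f\|^2 .
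\]
Now $\|f\|^2-\langle f,\Gamma f\rangle=\sum_{x,z}\Gamma(x,z)f(x)(f(x)-f(z))$. If $f(x)f(z)\ge0$, then $f(x)(f(x)-f(z))\le(f(x)^2-f(z)^2)_+$. Otherwise it equals $f(x)^2+|f(x)f(z)|$, and the pair contributes $\Gamma(x,z)f(x)^2$ to $\mathcal S$. By Cauchy--Schwarz and the bound on column sums,
\[
\|f\|^2-\langle f,\Gamma f\rangle\le\mathcal S+(s\mathcal S)^{1/2}\|f\|\le CT^{-0.03}\|f\|^2\le\|f\|^2/2 .\qedhere
\]
\end{proof}

\section{Mixing on the giant component}\label{s:final}

We now prove Theorem~\ref{main}. By Theorems~\ref{structure} and~\ref{mixthm}, a.a.s.\ $K$ is a single cluster and satisfies the upper bound in \eqref{mainrel}. All other clusters have fewer than $M$ vertices, by the definition of $K$. Put $\theta=\pr(o\in K)$. By Lemma~\ref{large}, a set of large constant size meets $K$ with probability at least $1/2$, so $\theta\ge c$. By \eqref{var}, a.a.s.\ $|K|=(\theta+o(1))n$.

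\begin{proof}[Proof of \eqref{mainmix}]
Let $\eps>0$ be a small constant, and let $t=C_2(\tunif(G)+M^2)$, where $C_2$ is large in terms of $\eps$. The continuous-time walk with transition matrix $e^{-t\Delta_\omega}$ preserves counting measure, and its jump chain is simple random walk.

\emph{Typical starting points.} We show that a.a.s.
\begin{equation}\label{typical}
\sum_{x,y\in K}\big|e^{-t\Delta_\omega}(x,y)-1/|K|\big|\le\eps n .
\end{equation}
If $t\ge\log^4n$, take $U=K$ and $M'=CM$. Otherwise take $M'=(\log n)^{0.4}$ and $U=\{x\in K:\sigma_x\le M'\}$. In the second case \eqref{smallsets} holds because a connected $A\subset U$ with $|A|<M$ either is a trap, of volume at most $M'$, or has $\vol(A)\le(CM)^{1/3}|\partial_\omega A|$. Also $\ex|K\setminus U|\le Cn\exp(-(\log n)^{0.2})$, and a.a.s.\ all degrees are $O(\log n)$, by Lemma~\ref{traps}. So in both cases a.a.s.\ $(1+t)\vol(K\setminus U)=o(n)$.

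Let $N$ be the time-$t$ transition matrix of the walk killed outside $U$. Entrywise, $N\le e^{-t\Delta_\omega}$. The walk started from counting measure on $K$ enters $K\setminus U$ at rate at most $\vol(K\setminus U)$, so the entries of $N$ sum to $|K|-o(n)$. Since $\|f\|\le\|f\|_K$, the $i$th largest eigenvalue of $N$ is at most $e^{-t\mu_i(U)}$. By Theorem~\ref{mixthm}(a),
\[
\operatorname{tr}N^2\le1+\sum_{i\ge2}e^{-ct\lambda_i}+n\exp\Big(-\frac{ct}{M'^2+\log n}\Big)\le1+\eps^2/4 .
\]
Therefore $\sum_{x,y\in K}(N(x,y)-1/|K|)^2\le\eps^2/4+o(1)$, and \eqref{typical} follows by Cauchy--Schwarz.

\emph{Bad starting points are sparse everywhere.} We use the fact that in high dimension no single edge has much effect on a walk with a spread-out start, an idea familiar from~\cite{BS}. Let $T$ be the least power of two with $T\ge\sqrt t$. It is a scale, by \eqref{heat}. Define
\[
g_1=\Big|\diag(\one_K)e^{-t\Delta_\omega}-\frac{\one_K\one_K^\top}{\theta n}\Big|\one,\qquad g_2=\frac1t\int_0^te^{-u\Delta_\omega}\min\{\deg_\omega,T^2\}\,du .
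\]
The matrix $\diag(\min\{\deg_\omega,T^2\})$ is $T^2$-stable, the constant matrix with entries $1/(\theta n)$ is $1/\theta$-stable, and $M\le T$. So by \eqref{stableheat} and the product rule, each $g_i$ has the form $w\one$ with $w$ a $T^{10}$-stable matrix. By transitivity, $\ex g_i(x)$ does not depend on $x$. Since $g_1$ is bounded, \eqref{typical} gives $\ex g_1\le2\eps$. Also $\ex g_2\le\beta$. Put
\[
B=\{x\in K:g_1(x)>1/2\text{ or }g_2(x)>1/\eps\}.
\]
By Lemma~\ref{conc}, a.a.s.\ $Q\one_B\le2Qg_1+\eps Qg_2\le C\eps$ on $V$. Choose $\eps$ so that this is at most $c_0$. By Theorem~\ref{mixthm}(b), simple random walk leaves $B$ in expected time at most $C(M^2+T\log n)\le Ct$.

\emph{Hitting large sets.} Let $Z\subset K$ have $\pi(Z)\ge1/4$. Put $v(x)=\ex_x\tau_Z$ and $v_*=\max v$. All degrees are a.a.s.\ below $T^2$, so $tg_2(x)$ is the expected number of jumps from $x$ by time $t$. For $x\in K\setminus B$, the Markov property at time $t$ gives
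\[
v(x)\le tg_2(x)+\sum_ye^{-t\Delta_\omega}(x,y)v(y)\le\frac t\eps+\frac{v_*}2+\frac1{\theta n}\sum_{y\in K}v(y).
\]
Since $\vol(K)\le Cn$, the last term is at most $C\ex_\pi\tau_Z\le C\trel(K)\le Ct$. Adding the time needed to leave $B$, we get $v_*\le Ct+v_*/2$. Theorem~\ref{hitting} finishes the proof.
\end{proof}

\begin{proof}[Proof of the lower bound in \eqref{mainrel}]
Let $\ell=\lfloor c\log n\rfloor$ with $c$ small. Call $x_0\in K$ a \emph{tip} if there is an open self-avoiding path $x_0,\dots,x_\ell$ such that no other open edge meets $x_0,\dots,x_{\ell-1}$.

The ball of radius $\ell$ about $o$ in $\omega$ has expected size at most $\sum_{i\le\ell}\beta^i\le n^{1/4}$. So with probability at least $\theta/2$, this ball has at most $\sqrt n$ vertices while $|\Cl_o|\ge\theta n/2$. In that case some vertex at depth $\ell$ of a breadth-first search tree has at least $M$ descendants. Hence there is an open self-avoiding path $o=x_0,\dots,x_\ell$ such that $x_\ell$ has a cluster of size at least $M$ after $x_0,\dots,x_{\ell-1}$ are deleted. The probabilities of these events, summed over paths, total at least $\theta/2$. Requiring all other edges at $x_0,\dots,x_{\ell-1}$ to be closed multiplies each probability by at least $e^{-\beta\ell}$, and makes the events disjoint. So the expected number of tips is at least $n^{3/4}$.

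Adding an edge $e$ creates tips only in the set $N_e$ of \eqref{Ne}, with $m=M$, and destroys at most four. By Lemma~\ref{freedman}, the number of tips has variance $O(nM^2)$. So a.a.s.\ there is a tip. The test function equal to $\ell-i$ at $x_i$, and to $0$ off the path, gives $\trel(K)\ge c\log^2n$.

We may now assume that $\lambda=\lambda_2\le1/\log^2n$. Let $L\phi=\lambda\phi$ with $\|\phi\|=1$. We have $(1-\lambda)^k\phi(x)^2\le P^k(x,x)$. Taking $k=\lceil1/\lambda\rceil$ and using both parts of \eqref{heat} gives $\max\phi^2\le\lambda^{10}$. By \eqref{var}, a.a.s.\ $\sum_K\phi^2=\theta+o(1)$ and $|\sum_K\phi|\le n^{1/4}$. Hence $\sum_{x\in K}(\phi(x)-z)^2\ge\theta/2$ for every real $z$. The energy $\En_\omega(\phi)$ is a sum of independent terms, with mean at most $\beta\lambda$ and variance at most $4\beta\lambda^{11}$, so it is a.a.s.\ at most $2\beta\lambda$. Using $\phi$ as a test function on $K$ gives $\trel(K)\ge c/\lambda$.
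\end{proof}

\end{document}
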